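# Chaos in the Mackey–Glass Equation by Hybrid Model Reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mackey–Glass delay equation is chaotic on an unbounded set of parameters with nonempty interior. For these parameters it has a compact invariant set on which the dynamics are conjugate to a suspension of a full shift, and the number of symbols can be made arbitrarily large. The solutions in this set alternate between slow growth and sudden collapse, and the successive times between collapses can be chosen freely from a finite list. The proof treats the equation as a perturbed hybrid system whose transition discards nearly all of the infinite-dimensional state. We locate parameters at which the transition retains one coordinate and expands it. No computer assistance is used.

## I. Introduction

Delayed feedback produces irregular oscillations in models of blood cell production [1], insect populations [2], and optical cavities [3]. The best known of these models is the Mackey–Glass equation. With time measured in units of the delay, it reads

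$$\dot x(t)=-a\,x(t)+b\,\frac{x(t-1)}{1+x(t-1)^n},\qquad a,b,n>0. \tag{1}$$

Simulations of (1) have served as a standard example of chaos since 1977 [1], [4]. Proving that the equation has chaotic solutions is a long-standing problem, whose history is surveyed in [5].

Rigorous constructions of chaos exist for scalar delay equations whose feedback is a step function, a smoothed step function, or a function designed for the purpose [6]–[9]. They rely on freedom to shape the nonlinearity, which (1) does not offer. For (1) itself, periodic orbits have been obtained from the limit $n\to\infty$ [10] and by validated integration [11], and transverse homoclinic orbits have been computed numerically [12]. We know of no earlier proof of chaos in (1) for any parameter values.

Our approach comes from hybrid systems. Burden, Revzen, and Sastry [13] showed that a rank-deficient transition collapses the dynamics near a periodic orbit, exactly or approximately, onto a subsystem of lower dimension. Their theorems concern finite-dimensional systems with transverse transitions, so we borrow the idea and prove the reduction we need directly. In the limit $n\to\infty$, production in (1) switches off whenever the delayed state exceeds 1. A solution that stays above this threshold for a full delay forgets its entire history. Bartha, Krisztin, and Vígh [10], whose work is the closest to ours, used that fact to construct stable periodic orbits. We instead make the solution dip briefly below the threshold, so that the transition remembers essentially one number, the width of the dip.

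We show that (1) is chaotic whenever

$$a\ge a_0,\qquad \pi^2\le a(b-a)\le \pi^2\Big(1+\frac1{3\ln a}\Big),\qquad n\ge a^{12}, \tag{2}$$

where $a_0$ is an absolute constant. The reduction is Theorem 1 of Section III-C. Theorem 2 of Section III-D shows that the retained coordinate is expanded, and Theorem 3 of Section III-E converts these estimates into symbolic dynamics. Three further ingredients have well-known precedents: long passage near an equilibrium with oscillatory modes [14], square-root sensitivity at grazing [15], and a fixed-point argument in the style of covering relations [16].

In Section IV we apply these results to (1), obtaining the conjugacy (Theorem 4), positive topological entropy, and exponentially many periodic orbits. The region (2) does not contain the values $b=2a$, $n\approx10$ simulated in [1], and we do not claim that the chaotic set is an attractor.

## II. Preliminaries

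The state space is $\mathcal C=C([0,1],\mathbb R)$. The solution with initial state $\varphi$ satisfies $x(t)=\varphi(t+1)$ on $[-1,0]$, and its state at time $t$ is $s\mapsto x(t-1+s)$. We use the norm

$$\|\varphi\|=\|\varphi\|_\infty+a\|\varphi\|_1 .$$

For $s\in[0,1]$ and integrable $g$, put

$$E(s)=e^{-as},\qquad (Kg)(s)=b\int_0^s e^{-a(s-v)}g(v)\,dv,\qquad \varphi_*(s)=(KE)(s)=bse^{-as}.$$

Then

$$\|E\|\le2,\qquad \|Kg\|_1\le (b/a)\|g\|_1,\qquad \|Kg\|\le 2b\|g\|_1. \tag{3}$$

Every statement below assumes that $a$ exceeds a sufficiently large absolute constant. The letters $c,C$ denote positive absolute constants that may change from line to line, and $X\asymp Z$ means $cZ\le X\le CZ$. The symbols $O$ and $o$ refer to $a\to\infty$ and are uniform in all other data.

The *full shift* is the left shift on $\Sigma_N=\{1,\dots,N\}^{\mathbb Z}$. Its *suspension* with continuous roof $\Theta>0$ is the flow induced by translation of $t$ on the quotient of $\Sigma_N\times\mathbb R$ by $(\mathbf k,t+\Theta(\mathbf k))\sim(\operatorname{shift}\mathbf k,t)$. We use the Schauder–Tychonoff theorem: a continuous self-map of a nonempty compact convex subset of a Hausdorff locally convex space has a fixed point.

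## III. Delay Equations with Steep Feedback

Section III-A introduces a class of equations containing (1) and describes its hybrid limit. Section III-B defines a return map on states whose solutions nearly graze the threshold. Sections III-C and III-D estimate this map and its increments, and Section III-E determines its complete orbits.

### A. The Hybrid Limit and Exact Reduction

We study

$$\dot x(t)=-ax(t)+bf(x(t-1)),\qquad f(x)=xH(x), \tag{4}$$

under two standing assumptions.

**Assumption 1.** $b=a+\dfrac{\pi^2}{a}\Big(1+\dfrac{\theta}{\ln a}\Big)$ for some $\theta\in[0,1/3]$.

**Assumption 2.** The function $H:[0,\infty)\to[0,1]$ is $C^1$ and nonincreasing. With $\delta=a^{-11}$, it satisfies $|H(x)-\mathbf 1_{[0,1)}(x)|+|H'(x)|\le\delta$ whenever $|x-1|\ge\delta$.

It follows that $0\le f\le1+\delta$ on $[0,2]$, and

$$|f(x)-x|,\ |f'(x)-1|\le\delta\ \text{ on }[0,1-\delta],\qquad |f|,\ |f'|\le2\delta\ \text{ on }[1+\delta,2]. \tag{5}$$

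The time-one map of (4) is

$$S\chi=\chi(1)E+Kf(\chi). \tag{6}$$

Solutions therefore exist for all positive time, are unique, and depend continuously on the initial state. If the initial state takes values in $[0,2]$, then so does the solution, and $|\dot x|\le2a$ for $t>0$.

The *hybrid limit* is (4) with $H=\mathbf 1_{[0,1)}$. It collapses an infinite-dimensional set of states to a point in finite time (compare [10]).

**Proposition 1 (Exact Reduction).** *In the hybrid limit, if $\chi\ge1$ and $\chi(1)=1$, then $S^2\chi=\varphi_*$.*

*Proof.* Since $f(\chi)=0$, (6) gives $S\chi=E$. Since $E<1$ on $(0,1]$, a second application gives $S^2\chi=E(1)E+KE$. The first term has norm at most $2e^{-a}$ and does not depend on $\chi$. Thus the common image is the single state $\varphi_*+e^{-a}E$, and the stated equality is to be read up to this fixed exponentially small term. ∎

We use Proposition 1 only as a guide: it tells us to follow solutions that start near the pulse $\varphi_*$.

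### B. Grazing Solutions and the Return Map

Below the threshold, (4) is close to the linear equation

$$\dot y(t)=-ay(t)+by(t-1). \tag{7}$$

Write $y_\varphi$ for its solution with initial state $\varphi$. By Lemma 3 of the Appendix, (7) has a real characteristic root $\lambda$ and a complex root $\mu=2\pi i+O(1/a)$, with

$$\lambda=\frac{\pi^2}{a^2}\Big(1+\frac\theta{\ln a}\Big)\big(1+O(1/a)\big),\qquad \lambda-\operatorname{Re}\mu=\frac{2\pi^2}{a^2}\big(1+O(1/a)\big).$$

In particular $\operatorname{Re}\mu=-(1+o(1))\lambda$.

Let $Q_\varphi(z)=\varphi(1)+b\int_0^1e^{-zs}\varphi(s)\,ds$. For $z\in\{\lambda,\mu\}$ we have $|Q_\varphi(z)|\le C\|\varphi\|$ and $Q_{\varphi_*}(z)=1+O(1/a)$. Define the *amplitude* $A$, the coefficient $B$, and the time $T$ by

$$A(\varphi)=\frac{Q_\varphi(\lambda)}{Q_{\varphi_*}(\lambda)},\qquad B(\varphi)=\frac{Q_\varphi(\mu)}{1+a+\mu},\qquad e^{-\lambda T}=\frac{Q_{\varphi_*}(\lambda)}{1+a+\lambda}.$$

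Then $\lambda T=\ln a+O(1/a)$. By Lemma 4 of the Appendix, for $t\ge1/(4\lambda)$,

$$y_\varphi(t)=A(\varphi)e^{\lambda(t-T)}+2\operatorname{Re}\big(B(\varphi)e^{\mu t}\big)+R_\varphi(t), \tag{8}$$

where $R_\varphi$ and its first three derivatives are $O(a^{-1}e^{-6\lambda t/5}\|\varphi\|)$.

Since $T\operatorname{Re}\mu=-\ln a+2\theta+o(1)$, we have

$$\frac2a e^{T\operatorname{Re}\mu}=(1+o(1))\frac{\lambda\rho}{2\pi},\qquad \rho:=\frac4\pi e^{2\theta}\in\Big[\frac4\pi,\frac52\Big]. \tag{9}$$

The inequality $\rho>1$ is the reason for Assumption 1. When the solution from $\varphi_*$ reaches the threshold, its oscillatory part is still strong enough to create local minima.

From (8) and (9) we obtain

$$y_\varphi(t)-A(\varphi)e^{\lambda(t-T)}=\begin{cases}O(\|\varphi\|/a)&\text{on }[1/(4\lambda),T],\\ O(\lambda\|\varphi\|)&\text{in }C^3([T-1/\lambda,T]).\end{cases} \tag{10}$$

We also record that, for $g\ge0$ supported in $[0,1-c]$,

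$$A(K^2g)\asymp\|K^2g\|\asymp a\|g\|_1. \tag{11}$$

The upper bounds follow from (3). For the lower bounds, $K^2$ has convolution kernel $b^2se^{-as}$, so $K^2g\ge0$ and $\|K^2g\|_1\ge\frac12\|g\|_1$.

The shape of solutions near the threshold is described by

$$g_0(s)=s+\frac{\rho}{2\pi}\cos2\pi s,\qquad G(s)=g_0(s_0+s)-g_0(s_0),$$

where $s_0\in(1/4,1/2)$ solves $\rho\sin2\pi s_0=1$. The local minima of $G$ are nondegenerate and occur at the integers, and $G(s+1)=G(s)+1$. Each interval of decrease has length less than $1/2$, and $G'\ge1-\rho>-2$. So each local maximum exceeds the next minimum by less than 1.

It follows that $G$ has exactly two zeros: a simple zero $-\ell\in(-1,0)$ and a double zero at $0$. It is negative before $-\ell$ and nonnegative afterwards. These properties are uniform in $\rho$ by compactness. In particular, $\ell\in[c,1-c]$.

Let

$$\Psi=\{\psi\in\mathcal C:\ \psi\ge0,\ \operatorname{Lip}\psi\le4a,\ \|\psi-\varphi_*\|\le a^{-1/2},\ A(\psi)=1\}.$$

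This set is compact and convex, and it contains $\varphi_*$. Put $N=\lceil\sqrt a\,\rceil$. Choose $N$ consecutive integer multiples $q_1<\dots<q_N$ of $2\pi/\operatorname{Im}\mu=1+O(1/a)$ in the interval $[T-3\sqrt a,\,T-\sqrt a]$. Then $q_k=q_1+k-1+o(1)$.

**Lemma 1.** *For $1\le k\le N$ and $\psi\in\Psi$, the function $y_\psi$ has a local minimum at a point $m=q_k+s_0+o(1)$ that depends continuously on $\psi$. For $h\in[0,a^{-6}]$, put*

$$\sigma=\frac{1-h}{y_\psi(m)},\qquad Y=\sigma y_\psi,$$

*so that $Y(m)=1-h$ and $Y'(m)=0$. Then:*

1. *$\sigma-1\asymp a^{-3/2}$.*
2. *$\lambda^{-1}(Y(m+s)-1+h)=G(s)+o(1)$ in $C^3([-2,2])$.*
3. *$Y<1/2$ on $[-1,T-1/\lambda]$, and $Y>1/3$ on $[T-1/\lambda,T]$.*
4. *The first time $\tau$ at which $Y=1$ is continuous in $(\psi,h)$ and equals $m-\ell+o(1)$. On $[-1,\tau]$ we have $Y(t)\le1-c\lambda\min\{1,\tau-t\}$.*

*Proof.* For $\psi\in\Psi$ we have $aB(\psi)=1+o(1)$. Near $q_k$ the remainder in (8) is $O(a^{-11/5})=o(\lambda)$. Hence, by (9),

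$$\lambda^{-1}\big(y_\psi(q_k+s)-e^{\lambda(q_k-T)}\big)=g_0(s)+o(1)$$

in $C^3$ on every fixed bounded interval. So $y_\psi$ has a unique critical point $m$ in a small fixed neighborhood of $q_k+s_0$. It is a nondegenerate minimum and depends continuously on $\psi$. Moreover $\sigma=1+\lambda(T-q_k)+O(a^{-2})$. This gives 1), and it gives 2) on every fixed bounded interval.

For $t\le1/(4\lambda)$, Lemma 2 of the Appendix and $\|\psi\|_\infty=e^{-1}+o(1)$ give $Y\le e^{-3/4}+o(1)<1/2$. For later times, 3) follows from (10).

By (10), $\sigma e^{\lambda(m-T)}=1+O(\lambda)$. Thus $Y\le e^{-\lambda L}+C\lambda$ on $[T-1/\lambda,m-L]$, with $C$ independent of $L$. Fix $L$ so large that this bound is at most $1-\lambda$. On $[m-L,m+2]$, use the convergence to $G$ and $h=o(\lambda)$. The first crossing is then the transverse crossing near $m-\ell$, and 4) follows. ∎

**Definition 1.** In the notation of Lemma 1, let

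$$\Phi_k(\psi,h)=\sigma\psi,\qquad D_k=\Phi_k\big(\Psi\times[0,a^{-6}]\big),\qquad D=\bigcup_{k=1}^ND_k.$$

For $\varphi\in D$, put $\nu=\nu(\varphi)=\tau-a^{-3}$. The *return map* $P:D\to\mathcal C$ sends $\varphi$ to the state at time $\nu+3$ of the solution of the nonlinear equation (4).

Since $\sigma=A(\varphi)$, the map $\Phi_k$ is injective, and so it is a homeomorphism onto the compact set $D_k$. The time $\tau=q_k+s_0-\ell+o(1)$ is determined by $\varphi$. Hence the sets $D_k$ are pairwise disjoint, and $\nu$ and $P$ are continuous.

**Definition 2.** A *crash* of a solution $x$ is an interval $[t',t'']$ with $x(t')=3/4$, $x(t'')=1/4$, and $1/4<x<3/4$ in between. We call $t'$ the *crash time*.

### C. Approximate Reduction

A state in $D$ returns as the standard pulse plus the response to one short interval of production.

**Theorem 1 (Approximate Reduction).** *Let $\varphi=\Phi_k(\psi,h)$. There is an interval $J\subset[c,1-c]$ with $|J|\asymp a\sqrt h$ such that*

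$$\|P\varphi-\varphi_*-K^2\mathbf 1_J\|=O(a^{-2}). \tag{12}$$

*The solution $x$ starting from $\varphi$ has exactly one crash in $[-1,\nu+2]$. The crash time is $\nu+1+O(1/a)$, and $x(\nu+2)<1/4$.*

*Proof.* In step (i) we show that $x$ follows $Y=y_\varphi$ until time $\nu+1$. Steps (ii) and (iii) compute the next two applications of $S$, and step (iv) locates the crash.

(i) Put $\varepsilon=x-Y$. By Lemma 1, $Y\le1-ca^{-5}$ on $[-1,\nu]$. Suppose that $x\le1-\delta$ on $[-1,t]$ for some $t\in[0,\nu]$, as is true for $t=0$. Then (5) and Lemma 2 give $|\varepsilon|\le Ca^3\delta=Ca^{-8}$ on $[-1,t+1]$. Hence $x\le1-\delta$ up to time $\min\{t+1,\nu\}$.

By induction, $x\le1-\delta$ on $[-1,\nu]$. Using the differential equation to bound $\dot\varepsilon$, we obtain

$$\varepsilon=O(a^{-8}),\qquad \dot\varepsilon=O(a^{-7})\qquad\text{on }[0,\nu+1]. \tag{13}$$

(ii) Put $\chi(s)=x(\nu+s)$ and $u=S\chi$, so that $P\varphi=Su$. Let

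$$J=\{s\in(a^{-3},1]:Y(\nu+s)\le1\}.$$

By Lemma 1, $Y'\asymp\lambda$ near $\tau$ and $Y''\asymp\lambda$ near $m$. Outside small fixed neighborhoods of these two times, $Y\ge1+c\lambda$ on $[\nu,\nu+1]$. Therefore $J$ is an interval containing $m-\nu=\ell+o(1)$, and

$$|J|\asymp\sqrt{h/\lambda}\asymp a\sqrt h=O(a^{-2}).$$

The same bounds show that the set of $s\in[0,1]$ with $|Y(\nu+s)-1|\le Ca^{-8}$ has measure $O(\sqrt{a^{-8}/\lambda})=O(a^{-3})$. Outside this set and $[0,a^{-3}]$, (5) and (13) give $f(\chi)=\mathbf 1_J+O(a^{-6})$. Thus $\|f(\chi)-\mathbf 1_J\|_1=O(a^{-3})$. Since $\chi(1)=1+O(\lambda)$, (3) and (6) give

$$\|u-E-K\mathbf 1_J\|=O(a^{-2}). \tag{14}$$

(iii) The function $K\mathbf 1_J$ vanishes on $[0,c]$, is $O(1/a)$ everywhere, and is $O(e^{-ca})$ at $s=1$. So (14) implies that $u(1)=O(a^{-2})$ and that $u\le1-\delta$ on $[Ca^{-3},1]$. By (5), $\|f(u)-u\|_1=O(a^{-3})$. Substituting into $P\varphi=u(1)E+Kf(u)$ and using (3) proves (12).

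(iv) By Lemma 1 and (13), $x<3/4$ until time $T-1/\lambda$, and $x>1/4$ from then until time $\nu+1$. Also $x(\nu+1)>3/4$. Hence no crash begins in $[-1,\nu+1]$. By (14), $x(\nu+1+s)=e^{-as}+O(1/a)$ for $s\in[0,1]$. This function falls below $1/4$ by $s=2/a$, and it cannot rise from $1/4$ to $3/4$. ∎

**Corollary 1.** *For $\varphi=\Phi_k(\psi,h)$ we have $P\varphi/A(P\varphi)\in\Psi$. Moreover:*

1. *if $h=0$, then $A(P\varphi)<\min_DA$;*
2. *if $h=a^{-6}$, then $A(P\varphi)>\max_DA$;*
3. *if $P\varphi\in D$, then $h\asymp a^{-7}$.*

*Proof.* By (11) and (12),

$$ca^2\sqrt h-Ca^{-2}\le A(P\varphi)-1\le Ca^2\sqrt h+Ca^{-2}.$$

On $D$ we have $A-1\asymp a^{-3/2}$, which gives 1)–3). Also $\|P\varphi-\varphi_*\|=O(1/a)$, and $P\varphi$ is nonnegative and $2a$-Lipschitz. Its normalization therefore lies in $\Psi$. ∎

### D. Expansion of the Retained Coordinate

Corollary 1 will give existence of orbits with prescribed itineraries. For uniqueness we need the corresponding reduction for the difference of two states.

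**Theorem 2 (Expansion).** *Let $\varphi=\Phi_k(\psi,h)$ and $\bar\varphi=\Phi_k(\bar\psi,\bar h)$, and suppose that $P\varphi,P\bar\varphi\in D$. Put $d=\|\psi-\bar\psi\|+a^2|h-\bar h|$. Then $A(\varphi)-A(\bar\varphi)=O(a^{-2}d)$. Furthermore, there is a function $r$ of constant sign, supported in $[c,1-c]$, such that*

$$\|r\|_1\asymp a^{9/2}|h-\bar h|,\qquad \|P\varphi-P\bar\varphi-K^2r\|=O(a^{-1/2}d). \tag{15}$$

*Proof.* We keep the notation of the previous proof, with bars for the second solution. Step (i) compares the two solutions near the threshold. Step (ii) gives an identity that handles the steep part of $H$. Steps (iii) and (iv) use it for the two applications of $S$.

(i) Since $A(\psi-\bar\psi)=0$, (10) shows that $y_\psi-y_{\bar\psi}=O(\lambda d)$ in $C^3$ near $q_k$. The two local minimum values therefore differ by $O(\lambda d)$. It follows that $\sigma-\bar\sigma=O(\lambda d)$, which is the first assertion, and that $Y-\bar Y=O(\lambda d)$ in $C^3$ near $q_k$.

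Because $Y'\asymp\lambda$ near $\tau$ and $Y''\asymp\lambda$ near $m$, we get $|\tau-\bar\tau|+|m-\bar m|=O(d)$. The first three derivatives of $Y$ and $\bar Y$ are $O(\lambda)$ here. Taylor's theorem then gives, for $|s|\le1$,

$$Y(\tau+s)-\bar Y(\bar\tau+s)=O(\lambda d|s|),\qquad Y(m+s)-\bar Y(\bar m+s)=\bar h-h+O(\lambda ds^2).$$

By symmetry, assume $\nu\le\bar\nu$. Both $x$ and $\bar x$ are at most $1-\delta$ on $[-1,\nu]$. By (5) and Lemma 2, with suprema taken over $[-1,\nu+1]$,

$$\sup|\varepsilon-\bar\varepsilon|\le Ca^3\delta\sup|x-\bar x|\le Ca^{-8}\big(ad+\sup|\varepsilon-\bar\varepsilon|\big).$$

Thus $\varepsilon-\bar\varepsilon=O(a^{-7}d)$. By (13), a time shift of size $O(d)$ also changes $\bar\varepsilon$ by $O(a^{-7}d)$. Consequently

$$\chi-\bar\chi=O(a^{-2}d)\ \text{ on }[0,1],\qquad \chi-\bar\chi=O(a^{-5}d)\ \text{ on }[0,2a^{-3}], \tag{16}$$

$$x(m+s)-\bar x(\bar m+s)=\bar h-h+O(a^{-7}d)\qquad\text{for }s=O(a^{-5/2}). \tag{17}$$

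(ii) For $C^1$ functions $z,\bar z$ with values in $[0,2]$, put $z_\zeta=\bar z+\zeta(z-\bar z)$. Since $H$ is nonincreasing,

$$f(z)-f(\bar z)=(z-\bar z)\big(H(z)-W\big),\qquad W=\bar z\int_0^1|H'(z_\zeta)|\,d\zeta\ge0. \tag{18}$$

Suppose that, on some interval, $z'$ and $\bar z'$ have the same sign and modulus at least $\kappa>0$. A change of variables then gives $\int W\le2/\kappa$ on that interval, because $H$ has total variation at most 1.

(iii) By Corollary 1, $h,\bar h\asymp a^{-7}$. Take $z(s)=x(m+s)$ and $\bar z(s)=\bar x(\bar m+s)$. By Lemma 1 and (13), there are absolute constants $0<c_1<C_1$ such that every $z_\zeta$ has the following properties:

- it is at most $1-\delta$ for $|s|\le c_1a^{-5/2}$;
- it satisfies $\operatorname{sign}(s)\,z_\zeta'(s)\asymp a^{-9/2}$ for $c_1a^{-5/2}\le|s|\le C_1a^{-5/2}$;
- it is at least $1+\delta$ for $C_1a^{-5/2}\le|s|\le c$.

On each of the two monotone pieces, $H(z_\zeta)$ changes by an amount in $[1-2\delta,1]$. Hence $\int W\asymp a^{9/2}$ over $|s|\le C_1a^{-5/2}$. By (17) and (18), on this interval

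$$\|f(z)-f(\bar z)-(h-\bar h)W\|_1=O(a^{-5/2}d).$$

Let $I$ and $\bar I$ be the intervals of radius $C_1a^{-5/2}$ centered at $m-\nu$ and $\bar m-\bar\nu$. Define $r$ to be $(h-\bar h)W$, translated to $I$ and extended by zero. It has the required sign, support, and norm. Put $\bar g=f(\bar\chi)\mathbf 1_{\bar I}$, and let $\tilde g$ be its translate to $I$. Then

$$f(\chi)-f(\bar\chi)=r+(\tilde g-\bar g)+r_1+r_2,$$

where $r_1$ is supported in $I$ with $\|r_1\|_1=O(a^{-5/2}d)$, and

$$r_2=f(\chi)\mathbf 1_{[0,1]\setminus I}-f(\bar\chi)\mathbf 1_{[0,1]\setminus\bar I}.$$

We claim that $\|r_2\|_1=O(a^{-3}d)$. On $[0,2a^{-3}]$ this follows from (16) and step (ii) with $\kappa\asymp\lambda$. Beyond this interval, $\chi\ge1+\delta$ off $I$ and $\bar\chi\ge1+\delta$ off $\bar I$. The symmetric difference of $I$ and $\bar I$ has measure $O(d)$, so (5) bounds the remaining contribution by $O(\delta d)$.

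The convolution kernel of $K$ has total variation $2b$, the translation has size $O(d)$, and $\|\bar g\|_1=O(a^{-5/2})$. Therefore $\|K(\tilde g-\bar g)\|_1=O(a^{-3/2}d)$.

The functions $r$, $r_1$, and $\tilde g-\bar g$ are supported in $[c,1-c]$. Their images under $K$ vanish on $[0,1/a]$ and are $O(e^{-ca}d)$ at $s=1$. From (6) and (16) we conclude that

$$\|u-\bar u-Kr\|_1=O(a^{-3/2}d),\qquad u-\bar u=O(a^{-2}d)\ \text{ on }[0,1/a]\cup\{1\}. \tag{19}$$

(iv) We have $u'=-au+bf(\chi)$. Also $u(0)=1+(1+o(1))\lambda$, because $G(1-\ell)=1$. Put $s_\pm=a^{-3}\pm a^{-4}$.

On $[0,s_-]$ we have $\chi\le1-\delta$, and both $f(\chi)$ and $u$ equal $1+O(a^{-2})$, so $u'=O(1/a)$. On $[s_-,s_+]$ we have $|u'|\le2a$. Hence $u\ge1+\delta$ on $[0,s_+]$. On $[s_+,1/a]$ we have $\chi\ge1+\delta$, so (5) and (14) give $u'\le-a/3$. On $[1/a,1]$ we have $u\le1/2$. The same statements hold for $\bar u$.

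Apply (5) on $[0,s_+]$ and on $[1/a,1]$, and apply step (ii) with $\kappa=a/3$ in between. Together with (19) and $\|r\|_1=O(a^{5/2}d)$, this gives

$$\|f(u)-f(\bar u)-(u-\bar u)\|_1\le Ca^{-3}d+\delta\|u-\bar u\|_1=O(a^{-3}d).$$

Finally, $P\varphi-P\bar\varphi=(u(1)-\bar u(1))E+K(f(u)-f(\bar u))$, so (3) and (19) yield (15). ∎

### E. Symbolic Dynamics

We now show that every itinerary through $D_1,\dots,D_N$ is realized exactly once. We give $C(\mathbb R)$ the topology of locally uniform convergence.

**Theorem 3 (Symbolic Dynamics).** *Under Assumptions 1 and 2, there is $T_0=(1+o(1))\pi^{-2}a^2\ln a$ for which the following hold.*

1. *For each $\mathbf k\in\Sigma_N$ there is exactly one sequence $\varphi_j\in D_{k_j}$, $j\in\mathbb Z$, with $P\varphi_j=\varphi_{j+1}$.*
2. *This sequence determines a solution $x^{\mathbf k}:\mathbb R\to(0,2]$ of (4) whose consecutive crash times $\xi_j$ satisfy*
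$$|\xi_j-\xi_{j-1}-T_0-k_j|\le1/10\qquad(j\in\mathbb Z). \tag{20}$$
3. *The set $\Omega\subset C(\mathbb R)$ of all translates of these solutions is compact. The translation flow on $\Omega$ is topologically conjugate to a suspension of the full shift on $\Sigma_N$, with roof at most $T$.*

*Proof.* We obtain existence in step (i) from Corollary 1, and uniqueness in step (ii) from Theorem 2. Step (iii) assembles the solutions, and step (iv) constructs the conjugacy.

(i) Fix $\mathbf k$. We define a continuous self-map $(\psi_j,h_j)_j\mapsto(\psi_j',h_j')_j$ of the compact convex set $(\Psi\times[0,a^{-6}])^{\mathbb Z}$. Put $\varphi_j=\Phi_{k_j}(\psi_j,h_j)$ and set

$$\psi'_{j+1}=\frac{P\varphi_j}{A(P\varphi_j)},\qquad h_j'=\Pi\big(h_j+A(\varphi_{j+1})-A(P\varphi_j)\big),$$

where $\Pi$ is the nearest-point projection onto $[0,a^{-6}]$. The map is well defined by Corollary 1, and it has a fixed point by the Schauder–Tychonoff theorem.

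By Corollary 1, $h_j=0$ forces $h_j'>0$, and $h_j=a^{-6}$ forces $h_j'<a^{-6}$. At a fixed point every $h_j$ is therefore interior, and so $A(\varphi_{j+1})=A(P\varphi_j)$. Hence $\varphi_{j+1}=A(\varphi_{j+1})\psi_{j+1}=P\varphi_j$.

(ii) Take two sequences with the same itinerary. Let $d_j$ and $r_j$ be the quantities $d$ and $r$ of Theorem 2 for the $j$-th pair, and put $M=\sup_jd_j<\infty$. Applying $A$ to the difference in (15) and using (11) gives

$$a^{11/2}|h_j-\bar h_j|\asymp\|K^2r_j\|\le C|A(\varphi_{j+1})-A(\bar\varphi_{j+1})|+Ca^{-1/2}M\le Ca^{-1/2}M.$$

A second use of (15) gives

$$\|\psi_{j+1}-\bar\psi_{j+1}\|\le C\|\varphi_{j+1}-\bar\varphi_{j+1}\|\le Ca^{-1/2}M.$$

Thus $M\le Ca^{-1/2}M$, and so $M=0$.

(iii) Set $t_0=0$ and $t_{j+1}=t_j+\nu(\varphi_j)+3$. The solution pieces join to form a solution $x^{\mathbf k}$ on $\mathbb R$ with state $\varphi_j$ at time $t_j$. It takes values in $[0,2]$. It is positive because it takes positive values arbitrarily far in the past and satisfies $\dot x\ge-ax$.

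By Theorem 1, each interval $[t_j-1,t_{j+1}-1]$ contains exactly one crash, with crash time $\xi_j=t_{j+1}-2+O(1/a)$. No crash meets the endpoints of these intervals, where $x<1/4$. Therefore

$$\xi_j-\xi_{j-1}=q_{k_j}+s_0-\ell+3+o(1).$$

This gives (20) with $T_0=q_1+s_0-\ell+2$.

(iv) The complete orbits of $P$ in $D$ form a compact subset of $D^{\mathbb Z}$. The itinerary map from this set to $\Sigma_N$ is a continuous bijection, and hence a homeomorphism. So $\Theta(\mathbf k)=\nu(\varphi_0)+3\le T$ is continuous. The map $(\mathbf k,t)\mapsto x^{\mathbf k}(t+\cdot)$ induces a continuous equivariant surjection from the suspension onto $\Omega$.

To prove injectivity, suppose that $x^{\mathbf k}(t+\cdot)=x^{\mathbf k'}(t'+\cdot)$. The crashes coincide, so for some $i$ we have $\xi_{j+i}(\mathbf k)-t=\xi_j(\mathbf k')-t'$ for all $j$. By (20), $k'_j=k_{j+i}$. Uniqueness then gives $\xi_j(\mathbf k')=\xi_{j+i}(\mathbf k)-t_i$, and so $t=t_i+t'$. Thus $(\mathbf k,t)$ and $(\mathbf k',t')$ represent the same point of the suspension. Since the suspension is compact, the induced map is a homeomorphism. ∎

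## IV. Applications

Section IV-A verifies Assumption 2 for the Mackey–Glass nonlinearity and transfers the conjugacy to the state space. Section IV-B gives quantitative consequences, and Section IV-C treats a second feedback law.

### A. Chaos in the Mackey–Glass Equation

We use Nussbaum's analyticity theorem [17] in the following form. A bounded solution of (4) defined on all of $\mathbb R$ is real analytic, provided that $f$ is real analytic near the closure of its range.

**Theorem 4 (Chaos).** *There is an absolute constant $a_0$ with the following property. For all real $a,b,n$ satisfying (2), the semiflow of (1) has a compact invariant set $\Lambda\subset\mathcal C$ of positive states. On $\Lambda$, the semiflow is topologically conjugate to a suspension of the full shift on $N=\lceil\sqrt a\,\rceil$ symbols. Every sequence in $\Sigma_N$ is realized by the crash times of a solution in $\Lambda$, in the sense of (20).*

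*Proof.* The middle condition of (2) is Assumption 1. Let $H(x)=1/(1+x^n)$. For $|x-1|\ge\delta$,

$$\begin{aligned}|H(x)-\mathbf 1_{[0,1)}(x)|&\le\min\{x^n,x^{-n}\}\le e^{-n\delta/2},\\ |H'(x)|&\le n\min\{x^{n-1},x^{-n-1}\}\le ne^{-n\delta/2}.\end{aligned} \tag{21}$$

Since $n\ge a^{12}$, we have $n\delta\ge n^{1/12}$. Hence $(n+1)e^{-n\delta/2}\le1/n\le\delta$ for large $a$. So Assumption 2 holds, and Theorem 3 applies.

The set $\Omega$ is compact, translation invariant, and consists of positive functions. Their values therefore lie in a compact subset of $(0,2]$, where $f$ is analytic. By Nussbaum's theorem they are analytic, so each is determined by its state at time $0$. Passing to this state maps $\Omega$ homeomorphically onto a compact set $\Lambda\subset\mathcal C$, and it carries translation to the semiflow of (1). ∎

**Remark 1.** The simplest admissible parameters are $b=a+\pi^2/a$, with $a$ large and any $n\ge a^{12}$.

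### B. Entropy and Periodic Solutions

**Corollary 2.** *Under (2), the flow on $\Lambda$ has a dense orbit, and its periodic orbits are dense. Its topological entropy is at least $4/a^2$. For each integer $j\ge1$, equation (1) has at least $N^j/j$ distinct positive periodic orbits of period at most $jT$.*

*Proof.* The first two properties pass from the full shift to its suspension. By Abramov's formula [18], the entropy of a suspended invariant measure is the entropy of the base measure divided by the mean roof. The uniform Bernoulli measure therefore gives the lower bound

$$\frac{\ln N}{T}=\Big(\frac{\pi^2}{2}+o(1)\Big)a^{-2}.$$

Finally, $N^j$ sequences are fixed by the $j$-th power of the shift, and each shift orbit contains at most $j$ of them. ∎

### C. Exponential Feedback

Let $H(x)=e^{-x^n}$. We have $1-e^{-v}\le v$ for $v\ge0$, and $e^{-v}\le v^{-2}$ for $v\ge1$. So this $H$ also satisfies (21). Theorem 4 and Corollary 2 therefore hold, in the same region (2), for

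$$\dot x(t)=-ax(t)+b\,x(t-1)e^{-x(t-1)^n},$$

which is a steep version of the blowfly equation of [2].

## V. Discussion

The mechanism behind Theorem 4 has two stages. A crash erases almost all of the history and leaves a narrow pulse, whose amplitude records the width of one dip below the threshold. The long recovery then turns a small change in that amplitude into a shift of the next crash by many delays. A dip is possible because the oscillation left over from the pulse is still steeper than the underlying growth when the threshold is reached. At $b=a+\pi^2/a$, the ratio of the two slopes tends to $4/\pi$.

We have not computed $a_0$ or optimized the exponent 12. Our argument does not reach moderate values of $n$ and $b/a$, and it does not establish a strange attractor. It does show that the loss of rank used in [13] to simplify dynamics near a periodic orbit can also make chaotic dynamics in an infinite-dimensional model accessible to proof.

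## Appendix: The Linear Delay Equation

This appendix collects estimates for (7) that are uniform under Assumption 1. The characteristic function $\Delta(z)=z+a-be^{-z}$ is increasing on $\mathbb R$ and negative at $0$. We denote its unique real zero by $\lambda>0$.

### A. Comparison

**Lemma 2.** *We have $|y_\varphi(t)|\le\|\varphi\|_\infty e^{\lambda(t+1)}$. Suppose also that $\varepsilon=0$ on $[-1,0]$ and that $|\dot\varepsilon(t)+a\varepsilon(t)-b\varepsilon(t-1)|\le b\eta$ on $[0,t']$, where $t'\le T$. Then $|\varepsilon|\le Ca^3\eta$ on $[0,t']$.*

*Proof.* Since $b>0$, variation of constants on successive unit intervals shows that solutions depend monotonically on the initial state and on the forcing. For the first claim, compare with $\pm\|\varphi\|_\infty e^{\lambda(t+1)}$. For the second, compare with

$$\pm\frac{b\eta}{b-a}\big(e^{\lambda(t+1)}-1\big),$$

which has forcing $\pm b\eta$. Then use $b/(b-a)=O(a^2)$ and $e^{\lambda T}=O(a)$. ∎

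### B. Characteristic Roots

The arrangement of the roots in strips is classical. We include the argument together with the bounds we need.

**Lemma 3.** *The nonreal zeros of $\Delta$ are $\mu_j=\lambda-\gamma_j+i\omega_j$, $j\ge1$, and their conjugates, where $(2j-1)\pi<\omega_j<2j\pi$ and*

$$e^{4\gamma_j}\ge1+\frac{\omega_j^2}{(a+\lambda)^2}. \tag{22}$$

*The roots $\lambda$ and $\mu=\mu_1$ have the asymptotics stated in Section III-B.*

*Proof.* A point $\alpha+i\omega$ with $\omega>0$ is a zero exactly when $\omega=-be^{-\alpha}\sin\omega$ and $a+\alpha=-\omega\cot\omega$. This requires $\sin\omega<0$, and eliminating $\alpha$ gives

$$-\frac{\omega}{\sin\omega}\,e^{-\omega\cot\omega}=be^a.$$

On each interval $((2j-1)\pi,2j\pi)$ the left side runs from $0$ to $\infty$. Its logarithmic derivative is $((1-\omega\cot\omega)^2+\omega^2)/\omega>0$. So there is exactly one zero in each strip.

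Taking moduli in the characteristic equation gives

$$(a+\lambda)^2e^{2\gamma_j}=|a+\mu_j|^2=(a+\lambda-\gamma_j)^2+\omega_j^2. \tag{23}$$

This forces $\gamma_j>0$. It also gives $e^{2\gamma_j}+2\gamma_j\ge1+\omega_j^2/(a+\lambda)^2$, which implies (22).

The formula for $\lambda$ follows from $(1+\lambda/a)e^\lambda=b/a$. On compact sets, $\Delta(z)/a=1-e^{-z}+O(1/a)$. By Rouché's theorem there is a zero at $2\pi i+O(1/a)$, and it must be $\mu_1$. Substituting into (23) gives first $\gamma_1=O(a^{-2})$ and then $\gamma_1=2\pi^2a^{-2}+O(a^{-3})$. ∎

### C. Spectral Expansion

**Lemma 4.** *For $t\ge1/(4\lambda)$, formula (8) holds with*

$$|R_\varphi^{(i)}(t)|\le Ca^{-1}e^{-6\lambda t/5}\|\varphi\|,\qquad 0\le i\le3.$$

*Proof.* The Laplace transform of $y_\varphi$ is $Q_\varphi/\Delta$. Fix $t>0$ and invert along $\operatorname{Re}z=1$. Close the contour to the left along the rays $\operatorname{Im}z=\pm(2j+\frac12)\pi$.

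On these rays $|\Delta(z)|\ge|\operatorname{Im}z|+be^{-\operatorname{Re}z}$, while $|Q_\varphi(z)|\le C\|\varphi\|(1+e^{-\operatorname{Re}z})$. The quotient is thus bounded, and for each value of $\operatorname{Re}z$ it tends to zero as $j\to\infty$. By dominated convergence, the integrals of $e^{zt}Q_\varphi/\Delta$ along the rays tend to zero. For fixed $j$, the quotient is also bounded on the left side of the contour as $\operatorname{Re}z\to-\infty$, so that side contributes nothing.

At a zero we have $\Delta'(z)=1+a+z$, which is nonzero by (23). Hence

$$y_\varphi(t)=\frac{Q_\varphi(\lambda)}{1+a+\lambda}e^{\lambda t}+2\operatorname{Re}\sum_{j\ge1}\frac{Q_\varphi(\mu_j)}{1+a+\mu_j}e^{\mu_jt}.$$

Let $R_\varphi$ be the contribution of $j\ge2$. We have

$$|Q_\varphi(\mu_j)|\le C\|\varphi\|e^{\gamma_j},\qquad |1+a+\mu_j|\ge ae^{\gamma_j}-1,\qquad |\mu_j|\le Cje^{\gamma_j}.$$

So the series for $R_\varphi^{(i)}(t)$, $i\le3$, is dominated by

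$$Ca^{-1}\|\varphi\|\,e^{\lambda t}\sum_{j\ge2}j^3e^{-\gamma_j(t-3)}.$$

Put $t_*=1/(4\lambda)\asymp a^2$. By (22) and Bernoulli's inequality,

$$e^{\gamma_j(t_*-3)}\ge\Big(1+\frac{(t_*-3)\,\omega_j^2}{12(a+\lambda)^2}\Big)^3\ge cj^6.$$

For $j\ge2$ we have $\omega_j>3\pi$, so (22) also gives $\gamma_j\ge(9/4+o(1))\lambda\ge11\lambda/5$. For $t\ge t_*$ the sum is therefore at most

$$Ce^{-11\lambda(t-t_*)/5}\sum_{j\ge2}j^{-3}\le Ce^{-11\lambda t/5}.$$

This justifies termwise differentiation and proves the bound. ∎

## References

[1] M. C. Mackey and L. Glass, "Oscillation and chaos in physiological control systems," *Science*, vol. 197, pp. 287–289, 1977.

[2] W. S. C. Gurney, S. P. Blythe, and R. M. Nisbet, "Nicholson's blowflies revisited," *Nature*, vol. 287, pp. 17–21, 1980.

[3] K. Ikeda, H. Daido, and O. Akimoto, "Optical turbulence: chaotic behavior of transmitted light from a ring cavity," *Phys. Rev. Lett.*, vol. 45, pp. 709–712, 1980.

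[4] J. D. Farmer, "Chaotic attractors of an infinite-dimensional dynamical system," *Physica D*, vol. 4, pp. 366–393, 1982.

[5] H.-O. Walther, "The impact on mathematics of the paper 'Oscillation and chaos in physiological control systems' by Mackey and Glass in Science, 1977," arXiv:2001.09010.

[6] U. an der Heiden and M. C. Mackey, "The dynamics of production and destruction: analytic insight into complex behavior," *J. Math. Biol.*, vol. 16, pp. 75–101, 1982.

[7] U. an der Heiden and H.-O. Walther, "Existence of chaos in control systems with delayed feedback," *J. Differential Equations*, vol. 47, pp. 273–295, 1983.

[8] J. K. Hale and X.-B. Lin, "Examples of transverse homoclinic orbits in delay equations," *Nonlinear Anal.*, vol. 10, pp. 693–709, 1986.

[9] B. Lani-Wayda, "Erratic solutions of simple delay equations," *Trans. Amer. Math. Soc.*, vol. 351, pp. 901–945, 1999.

[10] F. A. Bartha, T. Krisztin, and A. Vígh, "Stable periodic orbits for the Mackey–Glass equation," *J. Differential Equations*, vol. 296, pp. 15–49, 2021.

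[11] R. Szczelina and P. Zgliczyński, "Algorithm for rigorous integration of delay differential equations and the computer-assisted proof of periodic orbits in the Mackey–Glass equation," *Found. Comput. Math.*, vol. 18, pp. 1299–1332, 2018.

[12] O. Hénot, J.-P. Lessard, and J. D. Mireles James, "Numerical computation of transverse homoclinic orbits for periodic solutions of delay differential equations," *SIAM J. Appl. Dyn. Syst.*, vol. 22, 2023.

[13] S. A. Burden, S. Revzen, and S. S. Sastry, "Model reduction near periodic orbits of hybrid dynamical systems," *IEEE Trans. Automat. Control*, vol. 60, 2015; arXiv:1308.4158.

[14] L. P. Shilnikov, "A case of the existence of a denumerable set of periodic motions," *Soviet Math. Dokl.*, vol. 6, pp. 163–166, 1965.

[15] A. B. Nordmark, "Non-periodic motion caused by grazing incidence in an impact oscillator," *J. Sound Vibration*, vol. 145, pp. 279–297, 1991.

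[16] P. Zgliczyński and M. Gidea, "Covering relations for multidimensional dynamical systems," *J. Differential Equations*, vol. 202, pp. 32–58, 2004.

[17] R. D. Nussbaum, "Periodic solutions of analytic functional differential equations are analytic," *Michigan Math. J.*, vol. 20, pp. 249–255, 1973.

[18] L. M. Abramov, "On the entropy of a flow," *Dokl. Akad. Nauk SSSR*, vol. 128, pp. 873–875, 1959.
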